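\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,mathtools,fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\numberwithin{equation}{section}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bz}{\boldsymbol{z}}
\newcommand{\bp}{\boldsymbol{p}}
\newcommand{\GC}{\mathsf{GC}_2}
\DeclareMathOperator{\res}{res}
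\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{A Lefschetz theorem for strata of differentials and their top-weight cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A generalized stratum of differentials is cut out of a projective bundle over the moduli space of pointed curves by imposing one order of vanishing at a time. We prove that every step satisfies the Lefschetz hyperplane theorem for cohomology with compact supports. This holds in all genera, for all orders and residue conditions, and with coefficients in any rational local system on the moduli space of pointed curves. As a consequence, each stratum of holomorphic differentials supports the whole cohomology of the pointed mapping class group in its virtual cohomological dimension. We also show that the top-weight cohomology groups of the strata form a complex that computes Kontsevich's graph cohomology.
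\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

This paper compares the topology of strata of differentials with the topology of the moduli space of curves. Lee \cite{Lee} proposed to compute the boundary complex of the multi-scale compactification of a stratum, and to obtain results on its top-weight cohomology like those of Chan, Galatius and Payne \cite{CGP} for $\cM_g$. We show that the two problems are directly linked. The link is a Lefschetz theorem, which holds for all weights and also with twisted coefficients.

Fix $g\geq0$, $m\geq1$ and $n\geq0$ with $2g-2+m+n>0$, and put $\cM\coloneqq\cM_{g,m+n}$. We write the marked points as $\bz=\{z_1,\dots,z_m\}$ and $\bp=\{p_1,\dots,p_n\}$. Let
\[
\mu=(a_1,\dots,a_m,-b_1,\dots,-b_n),\qquad a_i\geq0,\quad b_j\geq1,
\]
be a tuple of integers, and let $R$ be a partition of the set $\bp$, with $|R|$ parts. A differential $\omega$ satisfies the \emph{residue condition} $R$ if $\sum_{p\in P}\res_p\omega=0$ for all $P\in R$. When the entries of $\mu$ add up to $2g-2$, the \emph{generalized stratum} $\cH^R_g(\mu)$ consists of the differentials that have these orders at the marked points and satisfy $R$. Its projectivization $\PP\cH^R_g(\mu)$ is a smooth closed substack of $\cM$, empty or of dimension $2g-2+m+n-|R|$. The holomorphic strata are the case $n=0$, the usual meromorphic strata are the case $|R|=1$, and the residueless strata are the case $|R|=n$. All of them have smooth compactifications with normal crossing boundary \cite{BCGGM,CMZ}.

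Connected components were classified by Kontsevich and Zorich \cite{KZ} for holomorphic strata and by Boissy \cite{Boi} for meromorphic strata. Residue conditions were treated by Lee \cite{Lee} and by Lee and Wong \cite{LW}. Dozier, Grushevsky and Lee \cite{DGL} used these results to prove that a component of dimension at least two of a usual stratum has a connected boundary complex; see also \cite{Ch2}. Mondello \cite{Mon} bounded the Dolbeault cohomological dimension of holomorphic strata by $g$. Chen \cite{Ch1} deduced the vanishing of homology above the complex dimension from affineness, for nonvarying strata and for strata with poles. We refer to \cite{CY} for a survey. None of these results is used in our proofs.

To relate a stratum to $\cM$, we drop the assumption on the sum of the entries of $\mu$. Set
\[
r(\mu)\coloneqq 2g-2-\sum_i a_i+\sum_j b_j,\qquad d(\mu)\coloneqq 2g-2+m+n-|R|+r(\mu).
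\]
Let $\cV(\mu)$ be the space of tuples $(X,\bz,\bp,\omega)$, where $\omega$ is a meromorphic differential, possibly zero, which is holomorphic outside $\bp$, satisfies $R$, and has
\[
\ord_{z_i}\omega\geq a_i,\qquad \ord_{p_j}\omega\geq-b_j .
\]
The fibers of $\cV(\mu)\to\cM$ are vector spaces of varying dimension. We denote the projectivization by $\cZ(\mu)$. It is empty if $r(\mu)<0$, and it equals $\PP\cH^R_g(\mu)$ if $r(\mu)=0$. If $r(\mu)>0$, there are $r(\mu)$ further zeroes, which may collide with each other and with the marked points. When all $a_i$ are zero, $\cV(\mu)$ is a vector bundle $\cE$ of rank
\[
\rho\coloneqq g+\sum_jb_j-|R|.
\]
For $n=0$ this is the Hodge bundle. In general $\cZ(\mu)$ is defined in $\PP\cE$ by $\sum_ia_i$ equations, and $d(\mu)=\dim\PP\cE-\sum_ia_i$ is its expected dimension.

The usual proof of the Lefschetz theorem rests on the complement of a hyperplane section being affine. Here the base $\cM$ is in general neither complete nor affine, and the layers of the closely related flag of Arbarello \cite{Arb} are almost never affine \cite{AM}. We replace affineness by two arguments. First, Serre duality and the Fourier--Sato transform \cite{KS} identify the compactly supported cohomology of $\cV(\mu)$ with that of a space of meromorphic \emph{functions}. Zeroes and poles exchange roles, and the residue condition becomes an equality of values. Second, we slice the resulting Hurwitz spaces by the real parts of the critical values, in the manner of Fox and Neuwirth \cite{FN}; see \cite{ETW} for their method applied to Hurwitz spaces. Our critical points are allowed to collide. We control the collisions with the normal form of a permutation that underlies the Jucys--Murphy elements and monotone Hurwitz numbers \cite{Juc,GGN}. It decomposes every slice into cells of one and the same dimension.

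\subsection{Main results}

Throughout, $\LL$ is a local system of finite-dimensional $\QQ$-vector spaces on $\cM$. We use the same letter for its pullbacks. Taking permutation representations, one sees that Theorems \ref{main1}, \ref{main2} and \ref{main3} also apply over every finite unramified cover of $\cM$.

\begin{theorem}\label{main1}
For all $g$, $\mu$, $R$ and $\LL$, the restriction map
\[
H^k_c(\PP\cE;\LL)\longrightarrow H^k_c(\cZ(\mu);\LL)
\]
is bijective for $k<d(\mu)$ and injective for $k=d(\mu)$.
\end{theorem}

\begin{definition}
For a subset $I\subset\bz\sqcup\bp$, let $\cV_I(\mu)\subset\cV(\mu)$ and $\cZ_I(\mu)\subset\cZ(\mu)$ be the open subsets on which the order of $\omega$ at each point of $I$ is \emph{equal} to the corresponding entry of $\mu$.
\end{definition}

Theorem \ref{main1} follows from the next result. It says that fixing the order at a single point gives the vanishing that an affine variety would have, however the unmarked zeroes collide.

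\begin{theorem}\label{main2}
If $I\neq\emptyset$, then $H^k_c(\cZ_I(\mu);\LL)=0$ for $k<d(\mu)$.
\end{theorem}

\begin{example}
Take $g\geq1$, $n=0$ and $r(\mu)=-1$. Then $\cZ(\mu)$ is empty, and Theorem \ref{main1} gives $H^k_c(\cM_{g,m};\LL)=0$ for $k\leq2g-3+m$. By Poincar\'e duality, $H^k(\cM_{g,m};\LL)=0$ for $k>4g-4+m$. This is the rational form of Harer's bound \cite{Har}, which our proof does not use.
\end{example}

The previous member of the flag is a stratum, and there we obtain the following refinement of Harer's bound.

\begin{theorem}\label{main3}
Let $g\geq1$ and let $\mu=(a_1,\dots,a_m)$ be any partition of $2g-2$ into nonnegative integers. Then the Gysin map
\[
H^{2g-2+m}(\PP\cH_g(\mu);\LL)\longrightarrow H^{4g-4+m}(\cM_{g,m};\LL)
\]
is surjective. Moreover, $H^k(\cM_{g,m}\setminus\PP\cH_g(\mu);\LL)=0$ for all $k\geq4g-4+m$.
\end{theorem}

We now turn to top-weight cohomology. Write $W^k(Y)\coloneqq W_0H^k_c(Y;\QQ)$. For $Y$ smooth of dimension $d$, this group is dual to the top-weight part of $H^{2d-k}(Y;\QQ)$. If $Y$ is also connected, it is the reduced cohomology in degree $k-1$ of the boundary complex of $Y$. When $r(\mu)=0$, we abbreviate
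\[
W(\mu)\coloneqq W^{d(\mu)}(\PP\cH^R_g(\mu)).
\]

\begin{theorem}\label{main4}
Assume $\rho>0$. The pullback $W^k(\cM)\to W^k(\cZ(\mu))$ is bijective for $k<d(\mu)$ and injective for $k=d(\mu)$. If $r(\mu)=0$, then $W^k(\PP\cH^R_g(\mu))=0$ for $k\neq d(\mu)$. Thus the boundary complex of each component of a generalized stratum has the rational homology of a wedge of spheres of dimension $d(\mu)-1$.
\end{theorem}

The groups $W(\mu)$ of adjacent strata are related by connecting homomorphisms. These are the cohomological counterpart of the surgery of breaking up a zero. For a partition $\lambda$, let $\ell(\lambda)$ be its number of parts and let $\Aut\lambda$ be the group permuting its equal parts. Let $H^k(\GC)_g$ be the cohomology of Kontsevich's graph complex in loop order $g$, graded as in \cite{Wil,CGP}.

\begin{theorem}\label{main5}
Let $g\geq2$. Breaking up a zero defines a complex
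\[
0\to C^1\to C^2\to\dots\to C^{2g-2}\to0,\qquad C^\ell=\bigoplus_{\lambda\vdash2g-2,\ \ell(\lambda)=\ell}W(\lambda)^{\Aut\lambda},
\]
and $H^\ell(C^\bullet)\cong H^{\ell-2}(\GC)_g$ for all $\ell$. Moreover, for $0\leq k\leq g-3$, the group $H^k(\GC)_g$ is a subquotient of the single group $W(2g-3-k,1^{k+1})$.
\end{theorem}

By Willwacher \cite{Wil}, $H^0(\GC)_g$ is the weight $g$ part of the Grothendieck--Teichm\"uller Lie algebra. All of it therefore occurs in the top-weight cohomology of $\PP\cH_g(2g-3,1)$. If the order at some marked point is held fixed, the analogous complexes are exact except at the end.

\begin{theorem}\label{main6}
Let $R$ be any residue condition.
\begin{enumerate}
\item Suppose $r\coloneqq r(\mu)\geq1$. Breaking up the unmarked zeroes makes the groups
\[
C^\ell(\mu)=\bigoplus_{\lambda\vdash r,\ \ell(\lambda)=\ell}W(\lambda,\mu)^{\Aut\lambda},\qquad 1\leq\ell\leq r,
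\]
into a complex, and $H^\ell(C^\bullet(\mu))=0$ for $\ell<r$.
\item Suppose $r(\mu)=0$, $a_1\geq2$ and $m+n\geq2$. Then breaking off a simple zero gives an injection
\[
W(\mu)\hookrightarrow W(1,a_1-1,a_2,\dots,a_m,-b_1,\dots,-b_n).
\]
\end{enumerate}
\end{theorem}

These results do not finish the computation proposed in \cite{Lee}. We do not determine the number of spheres in the top dimension, nor the integral homotopy type of the boundary complex. Also, Theorem \ref{main3} concerns the whole stratum and not each of its components.

\subsection{Outline of the paper}

\begin{itemize}
\item In Section \ref{sec:prelim}, we collect the facts on compact supports and weights that we need.
\item In Section \ref{sec:dual}, we prove the duality between differentials and functions.
\item In Section \ref{sec:col}, we define a combinatorial space of columns and decompose it into cells.
\item In Section \ref{sec:hur}, we use these cells to prove a vanishing theorem for spaces of functions.
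\item In Section \ref{sec:lef}, we prove Theorems \ref{main1}, \ref{main2} and \ref{main3}.
\item In Section \ref{sec:top}, we prove Theorems \ref{main4}, \ref{main5} and \ref{main6}.
\end{itemize}

\section{Compact supports and weights}\label{sec:prelim}

In this section, we fix conventions and recall standard facts; see \cite{KS} for the sheaf theory. Choose a finite unramified Galois cover of $\cM$ that is a smooth variety, for example by level three structures. Rational cohomology over $\cM$ is the invariant part of the cohomology over this cover. So from now until the end of the proof of Theorem \ref{main1}, we pull all moduli spaces back to the cover without changing notation. They are then locally compact Hausdorff spaces.

\subsection{The first nonvanishing degree}

For a space $Y$ with a local system $\LL$, put
\[
c(Y)\coloneqq\inf\{k: H^k_c(Y;\LL)\neq0\}\in\{0,1,\dots,\infty\}.
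\]

\begin{lemma}\label{basic}
The number $c$ has the following properties.
\begin{enumerate}
\item If $Y'\subset Y$ is closed with complement $U$, then
\[
c(Y)\geq\min\{c(U),c(Y')\},\quad c(U)\geq\min\{c(Y),c(Y')+1\},\quad c(Y')\geq\min\{c(Y),c(U)-1\}.
\]
\item If all fibers $\Phi$ of a continuous map $Y\to S$ satisfy $c(\Phi)\geq k$, then $c(Y)\geq k$.
\item If $\widetilde Y\to Y$ is a surjective finite covering, then $c(Y)\geq c(\widetilde Y)$.
\item If $\widetilde Y\to Y$ is a principal $\CC^*$-bundle, then $c(\widetilde Y)=c(Y)+1$.
\end{enumerate}
In (3) and (4) the coefficients on $\widetilde Y$ are pulled back from $Y$.
\end{lemma}

\begin{proof}
Part (1) follows from the long exact sequence
\begin{equation}\label{les}
\dots\to H^k_c(U;\LL)\to H^k_c(Y;\LL)\to H^k_c(Y';\LL)\to H^{k+1}_c(U;\LL)\to\cdots.
\end{equation}
Part (2) follows from base change and the Leray spectral sequence with compact supports. Part (3) follows from the transfer. In (4), the spectral sequence has two rows $E_2^{p,1}=E_2^{p,2}=H^p_c(Y;\LL)$, and the term $E_2^{c(Y),1}$ survives.
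\end{proof}

\subsection{Weight zero}\label{subsec:weight}

Let $Y$ be a quasi-projective variety, or a quotient of one by a finite group. The functor $W_0$ is exact, so \eqref{les} gives a long exact sequence of the groups $W^k$ for every closed subvariety. We have $W^k(Y)=0$ for $k>\dim Y$ by \cite{Del}. The projective bundle formula shows that passing to a projective bundle over $Y$ does not change $W^k$. The description of $W^k$ by the boundary complex, in the case of stacks, is given in \cite{CGP}. It is also proved there that, for $g\geq2$,
\begin{equation}\label{cgp}
W^{2g+k}(\cM_g)\cong H^k(\GC)_g .
\end{equation}

\section{Duality between differentials and functions}\label{sec:dual}

In this section, we replace $\cV(\mu)$ by a space of meromorphic functions. Let $\cJ$ be the vector bundle on $\cM$ with fiber $\bigoplus_iK_X/K_X(-a_iz_i)$. Taking jets at the points $z_i$ defines a map of vector bundles $\varphi:\cE\to\cJ$, and $\cV(\mu)$ is its fiberwise kernel. The residue pairing identifies the fiber of $\cJ^\vee$ with the space $\bigoplus_i\cO_X(a_iz_i)/\cO_X$ of principal parts. Let
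\[
\cF(\mu)\subset\cJ^\vee
\]
be the fiberwise kernel of the transpose $\varphi^\vee:\cJ^\vee\to\cE^\vee$.

\begin{lemma}\label{functions}
The fiber of $\cF(\mu)$ over $(X,\bz,\bp)$ is the space, modulo constants, of meromorphic functions $f$ on $X$ with the following properties:
\begin{itemize}
\item $f$ is holomorphic outside $\bz$, and has a pole of order at most $a_i$ at $z_i$;
\item for each $P\in R$ there is a number $c_P$ such that $\ord_{p_j}(f-c_P)\geq b_j$ for all $p_j\in P$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $A=\sum a_iz_i$ and $B=\sum b_jp_j$. The fiber of $\cE$ is the common kernel of the functionals $\sum_{p\in P}\res_p$ on $H^0(K_X(B))$. So a tuple $(\pi_i)$ of principal parts annihilates it if and only if there are numbers $c_P$ with
\[
\sum_i\res_{z_i}(\pi_i\omega)+\sum_{P\in R}\sum_{p\in P}\res_p(c_P\omega)=0\qquad\text{for all }\omega\in H^0(K_X(B)).
\]
Regard the $\pi_i$ and the $c_P$ as a section of $\cO_X(A)/\cO_X(-B)$. By Serre duality, the displayed condition says that its image in $H^1(\cO_X(-B))$ vanishes. This means that it lifts to some $f\in H^0(\cO_X(A))$. Finally, the principal parts determine $f$ up to a constant.
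\end{proof}

Put $e(\mu)\coloneqq\operatorname{rk}\cE-\operatorname{rk}\cJ=\rho-\sum_ia_i$. The expected dimensions of $\cV(\mu)$ and $\cF(\mu)$ are
\begin{equation}\label{dims}
d(\mu)+1=\dim\cM+e(\mu)\qquad\text{and}\qquad d^*(\mu)\coloneqq\dim\cM-e(\mu).
\end{equation}
The next statement is the basic property of the Fourier--Sato transform, also known as dimensional reduction. We include the proof.

\begin{proposition}\label{fourier}
There are isomorphisms $H^k_c(\cV(\mu);\LL)\cong H^{k-2e(\mu)}_c(\cF(\mu);\LL)$. In particular,
\[
c(\cV(\mu))\geq d(\mu)+1\quad\Longleftrightarrow\quad c(\cF(\mu))\geq d^*(\mu).
\]
\end{proposition}

\begin{proof}
Consider
\[
Y\coloneqq\{(\omega,\pi)\in\cE\oplus\cJ^\vee:\re\langle\varphi(\omega),\pi\rangle\geq0\}.
\]
Over a point of $\cE\setminus\cV(\mu)$, the fiber of $Y\to\cE$ is a closed half-space. It has no cohomology with compact supports. Over $\cV(\mu)$, the space $Y$ is the pullback of $\cJ^\vee$. Lemma \ref{basic}(2), the sequence \eqref{les} and the Thom isomorphism give
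\[
H^k_c(Y;\LL)\cong H_c^{k-2\operatorname{rk}\cJ}(\cV(\mu);\LL).
\]
The projection to $\cJ^\vee$ gives $H^k_c(Y;\LL)\cong H_c^{k-2\operatorname{rk}\cE}(\cF(\mu);\LL)$ in the same way. The last assertion follows from \eqref{dims}.
\end{proof}

\section{The space of columns}\label{sec:col}

In this section, we study a model for branched covers whose branch points move along a vertical line. The section is purely combinatorial.

\subsection{Columns}

Fix integers $D\geq1$ and $N\geq0$. We keep the numbers $b_j$ and the partition $R$, and we write $P(j)$ for the part containing $p_j$. Fixed points of a permutation count as cycles, and we regard a cycle as a subset of $\{1,\dots,D\}$. The \emph{length} $|\sigma|$ of $\sigma\in S_D$ is $D$ minus its number of cycles. It is subadditive under products. A factorization $\sigma=\tau_k\cdots\tau_1$ is \emph{reduced} if $|\sigma|=\sum_i|\tau_i|$.

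\begin{definition}
A \emph{column} $\gamma$ consists of the following data:
\begin{itemize}
\item permutations $\sigma_h\in S_D$, indexed by heights $h\in\RR$, with $\sum_h|\sigma_h|=N$;
\item a height $y_P\in\RR$ for each $P\in R$;
\item for each $j$, a cycle $C_j$ of $\sigma_{y_{P(j)}}$ with at least $b_j$ elements, such that the $n$ pairs $(y_{P(j)},C_j)$ are distinct.
\end{itemize}
A height $h$ is \emph{special} if $\sigma_h\neq1$ or if $h$ is one of the $y_P$. We denote the set of columns by $\cC$.
\end{definition}

For small $\epsilon>0$, let $U_\epsilon(\gamma)$ be the set of columns $\gamma'$ with the following properties:
\begin{itemize}
\item $\sigma'_{h'}=1$ unless $|h'-h|<\epsilon$ for some special height $h$ of $\gamma$;
\item for each such $h$, the product of the $\sigma'_{h'}$ with $|h'-h|<\epsilon$, with larger heights on the left, equals $\sigma_h$;
\item $|y'_P-y_P|<\epsilon$ for all $P$, and $C'_j\subset C_j$ for all $j$.
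\end{itemize}
These sets are a basis for a topology on $\cC$. Since $\gamma$ and $\gamma'$ have the same total length, each of the factorizations of the $\sigma_h$ above is reduced. The goal of this section is the following statement.

\begin{proposition}\label{cells}
The space $\cC$ has a finite filtration by closed subsets whose successive differences are topological disjoint unions of open cells. All the cells have dimension
\[
\delta\coloneqq N+|R|-\sum_j(b_j-1).
\]
\end{proposition}

\subsection{Reduced factorizations}

For $\sigma\in S_D$, let $L(\sigma)$ be the set of letters that are not the smallest in their cycle. It has $|\sigma|$ elements. Put $w(\sigma)\coloneqq\sum_{q\in L(\sigma)}q$.

\begin{lemma}\label{reduced}
Let $\sigma=\tau_k\cdots\tau_1$ be reduced. Then every cycle of every $\tau_i$ is contained in a cycle of $\sigma$, and $w(\sigma)\leq\sum_iw(\tau_i)$. If equality holds, the sets $L(\tau_i)$ are pairwise disjoint.
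\end{lemma}

\begin{proof}
Form a graph on $\{1,\dots,D\}$ as follows. For each $i$ and each $q\in L(\tau_i)$, join $q$ to the smallest letter of its $\tau_i$-cycle. There are $|\sigma|$ edges, so there are at least $D-|\sigma|$ connected components. Each of the $D-|\sigma|$ cycles of $\sigma$ lies in one component. So the components are the cycles of $\sigma$, which proves the first claim.

Let $l_t(\sigma)$ be the number of elements of $L(\sigma)$ larger than $t$. For $1\leq t\leq D$, collapse $\{1,\dots,t\}$ to one vertex. The new graph has $D-t+1$ vertices. It has one component containing the collapsed vertex, and one more for each cycle of $\sigma$ inside $\{t+1,\dots,D\}$. So the number of vertices minus the number of components is $l_t(\sigma)$. This is at most the number of edges that are not loops, and hence
\[
l_t(\sigma)\leq\sum_il_t(\tau_i).
\]
For $t=0$ the two sides are equal. Summing over $t\geq0$ gives the inequality for $w$. If it is an equality, then equality holds for every $t$. Subtracting the equalities for $t=q-1$ and $t=q$ shows that $q$ lies in at most one $L(\tau_i)$.
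\end{proof}

\subsection{Coordinates}\label{subsec:coord}

For $\sigma\in S_D$, let $\sigma^{(q)}\in S_q$ be obtained by deleting the letters larger than $q$ from the cycle notation. If $q\notin L(\sigma)$, then $\sigma^{(q)}=\sigma^{(q-1)}$. Otherwise $\sigma^{(q)}=(a\ q)\,\sigma^{(q-1)}$ for a unique $a<q$, and this inserts $q$ into the cycle containing $a$.

We apply this at every height of a family $(\sigma_h)$. Let $T^{(q)}(h)$ be the product of the $\sigma^{(q)}_{h'}$ over $h'\leq h$, with larger heights on the left. Let
\begin{equation}\label{order}
v_{q,1}<\dots<v_{q,n_q}
\end{equation}
be the heights $h$ with $q\in L(\sigma_h)$. Note that $\sum_qn_q=N$. At $h=v_{q,k}$, there is a unique $\alpha_{q,k}\in\{1,\dots,q-1\}$ with
\begin{equation}\label{insert}
\sigma^{(q)}_h=\bigl(T^{(q-1)}(h)\alpha_{q,k}\ \ q\bigr)\,\sigma^{(q-1)}_h .
\end{equation}
By induction on $q$, families $(\sigma_h)$ of total length $N$ correspond bijectively to pairs $(\alpha,v)$. Here $\alpha$ is the finite datum consisting of the numbers $n_q$ and $\alpha_{q,k}$, and $v\in\RR^N$ satisfies \eqref{order}.

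Equation \eqref{insert} says that $T^{(q-1)}(h)^{-1}T^{(q)}(h)$ is multiplied on the left by $(\alpha_{q,k}\ q)$ when $h$ passes $v_{q,k}$. It does not change at other heights. Therefore
\begin{equation}\label{product}
T^{(q)}(h)=T^{(q-1)}(h)\,(\alpha_{q,k}\ q)\cdots(\alpha_{q,1}\ q),\qquad k=\#\{i:v_{q,i}\leq h\}.
\end{equation}
So, for fixed $\alpha$, a small change of $v$ alters $T^{(q)}$ only near the heights at which it jumps. In other words, each family $(\sigma^{(q)}_h)$ depends continuously on $v$: nearby, each of its members is replaced by a reduced factorization.

For a column $\gamma$, let $\Sigma_j$ be the set of the $b_j$ smallest elements of $C_j$. We call $(\alpha,\Sigma_1,\dots,\Sigma_n)$ the \emph{type} of $\gamma$, and $(y,v)$ its \emph{coordinates}. There are finitely many types, and a column is determined by its type and its coordinates. The \emph{weight}
\[
w(\gamma)\coloneqq\sum_hw(\sigma_h)+\sum_j\sum_{q\in\Sigma_j}q
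\]
depends only on the type.

\begin{lemma}\label{filtration}
The sets $\{w\leq t\}$ are closed in $\cC$. On each set $\{w=t\}$ the type is locally constant. The coordinates map the columns of a given type homeomorphically onto a subset of $\RR^{|R|+N}$.
\end{lemma}

\begin{proof}
Let $\gamma^i\to\gamma$. For large $i$, the first sum in $w(\gamma)$ is at most the first sum in $w(\gamma^i)$, by Lemma \ref{reduced}. The same holds for the second sum, since $C^i_j\subset C_j$. This proves the first claim.

Suppose in addition that $w(\gamma^i)=w(\gamma)$. Then both inequalities are equalities for large $i$. The second equality gives $\Sigma^i_j=\Sigma_j$. Every subsequence has a further subsequence on which $\alpha^i$ is a constant $\alpha'$ and $v^i$ converges to some $v'$. The entries of $v'$ are special heights of $\gamma$. By the equality case of Lemma \ref{reduced}, two heights $v^i_{q,k}$ with the same $q$ cannot converge to the same special height. So $v'$ satisfies the strict inequalities \eqref{order}. By \eqref{product}, the family defined by $(\alpha',v')$ has the same function $T^{(D)}$ as $\gamma$ outside a finite set. So it is the family $(\sigma_h)$, and $(\alpha',v')=(\alpha,v)$. Thus $\gamma^i$ eventually has the type of $\gamma$, and its coordinates converge to those of $\gamma$.

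Conversely, suppose that $\gamma^i$ and $\gamma$ have the same type and that the coordinates converge. The families of permutations converge by \eqref{product}. By Lemma \ref{reduced}, for large $i$ the cycle $C^i_j$ lies in a cycle of $\sigma_{y_{P(j)}}$. That cycle contains $\Sigma_j$, so it is $C_j$. Hence $\gamma^i\to\gamma$.
\end{proof}

\subsection{Convexity}

We call a subset of a Euclidean space a \emph{convex cell} if it is nonempty, convex, and open in its affine span.

\begin{proof}[Proof of Proposition \ref{cells}]
We filter $\cC$ by weight. Fix a type, and let $Y$ be the set of coordinates of the columns of this type. By Lemma \ref{filtration}, it suffices to write $Y$ as a finite disjoint union of convex cells of dimension $\delta$, each open in $Y$. We add the letters $q=1,\dots,D$ one at a time.

Two cycles at the same height coincide exactly when their smallest letters do. So let $Y_0\subset\RR^{|R|}$ be defined by
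\[
y_{P(j)}\neq y_{P(j')}\qquad\text{whenever }j\neq j'\text{ and }\min\Sigma_j=\min\Sigma_{j'}.
\]
Define $Y_q\subset Y_{q-1}\times\RR^{n_q}$ by \eqref{order} and by the following condition, for each $j$ with $\min\Sigma_j\leq q\leq\max\Sigma_j$:
\begin{equation}\label{cond}
\Sigma_j\cap\{1,\dots,q\}\text{ is a cycle of }\sigma^{(q)}_{y_{P(j)}}.
\end{equation}
Taken over all these $q$, the conditions say that $\Sigma_j$ consists of the $b_j$ smallest letters of a cycle of $\sigma_{y_{P(j)}}$. Hence $Y_D=Y$.

Let $s_q$ be the number of $j$ with $q\in\Sigma_j$ and $q\neq\min\Sigma_j$. We claim that $Y_q$ is a finite disjoint union of convex cells, each open in $Y_q$ and of dimension
\[
|R|+\sum_{q'\leq q}(n_{q'}-s_{q'}).
\]
For $q=D$ this number is $\delta$. The claim is clear for $q=0$. Let $K$ be one of the cells of $Y_{q-1}$.

Consider an index $j$ with $\min\Sigma_j<q\leq\max\Sigma_j$. Write $y=y_{P(j)}$ and $S=\Sigma_j\cap\{1,\dots,q-1\}$. At every point of $K$, the set $S$ is a cycle of $\sigma^{(q-1)}_y$. We first check that
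\[
A_j\coloneqq T^{(q-1)}(y)^{-1}(S)
\]
is constant on $K$. Near a given point of $K$, the permutation $\sigma_y^{(q-1)}$ is replaced by a reduced factorization at heights in a small interval $(y-\epsilon,y+\epsilon)$. Every factor preserves $S$, by Lemma \ref{reduced}. So at all nearby points $A_j=T^{(q-1)}(y-\epsilon)^{-1}(S)$, where $y$ is the value at the given point. The permutation $T^{(q-1)}(y-\epsilon)$ does not change. Thus $A_j$ is locally constant, and $K$ is connected.

By \eqref{insert}, condition \eqref{cond} takes the following form over $K$.
\begin{enumerate}
\item If $q=\min\Sigma_j$, then $v_{q,k}\neq y_{P(j)}$ for all $k$.
\item If $q\notin\Sigma_j$, then $v_{q,k}\neq y_{P(j)}$ for all $k$ with $\alpha_{q,k}\in A_j$.
\item If $q\in\Sigma_j$ and $q\neq\min\Sigma_j$, then $v_{q,k}=y_{P(j)}$ for some $k=k(j)$ with $\alpha_{q,k}\in A_j$.
\end{enumerate}
In (3), the index $k(j)$ is unique and locally constant, by \eqref{order}. Different $j$ give different $k(j)$. Indeed, otherwise two of the cycles in \eqref{cond} would lie at the same height and share the letter $q$. They would then have the same smallest letter, contrary to the definition of $Y_0$.

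Now fix the indices $k(j)$, and fix the signs of the nonzero differences in (1) and (2). These choices divide the part of $Y_q$ over $K$ into finitely many open subsets. Each is defined in $K\times\RR^{n_q}$ by strict linear inequalities and by $s_q$ equations, which eliminate $s_q$ different variables $v_{q,k}$. So each is empty or a convex cell of dimension $\dim K+n_q-s_q$. This proves the claim.
\end{proof}

\section{Spaces of meromorphic functions}\label{sec:hur}

In this section, we prove that $c(\cF(\mu))\geq d^*(\mu)$. Let $I\subset\bz$ be a subset with $a_i\geq1$ for all $z_i\in I$. Denote by $\cF_I(\mu)\subset\cF(\mu)$ the open subset where $f$ has a pole of order exactly $a_i$ at each $z_i\in I$.

\subsection{Hurwitz spaces}

We begin with the case in which the polar divisor is fixed.

\begin{proposition}\label{hurwitz}
If all $a_i\geq1$, then $c(\cF_{\bz}(\mu))\geq d^*(\mu)$.
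\end{proposition}

\begin{proof}
Each $f$ has degree $\sum a_i$, and $df$ has
\[
N=2g-2+m+\sum_ia_i
\]
zeroes, counted with multiplicity. With this $N$, the number $\delta$ of Proposition \ref{cells} is
\[
\delta=2g-2+m+n+|R|+\sum_ia_i-\sum_jb_j=d^*(\mu)+1 .
\]
Let $\nu(f)$ be the average of the $N$ finite critical values and the $n$ values $f(p_j)$. Here $N+n>0$, by stability. Let $H$ be the space of tuples $(X,\bz,\bp,f)$ that represent points of $\cF_{\bz}(\mu)$ and satisfy $\re\nu(f)=0$. Then $H\cong\cF_{\bz}(\mu)\times\RR$, so we must prove $c(H)\geq\delta$.

The real parts of the critical values and of the $f(p_j)$ define a continuous map
\[
H\longrightarrow\operatorname{Sym}^N(\RR)\times\RR^n.
\]
By Lemma \ref{basic}(2), it suffices to prove $c(\Phi)\geq\delta$ for each fiber $\Phi$.

Let $x_1<\dots<x_t$ be the distinct real parts occurring on $\Phi$, and let $\eta>0$ be less than half of each gap between them. A \emph{sheet} is a connected component of the preimage under $f$ of one of the strips $\{x_s-\eta<\re<x_s\}$. The strips are simply connected and contain no critical values, so there are $D=t\sum a_i$ sheets. Let $\widetilde\Phi\to\Phi$ be the finite covering given by the numberings of the sheets by $1,\dots,D$.

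For a point of $\widetilde\Phi$ and $h\in\RR$, define $\sigma_h\in S_D$ as follows. On the sheets over the $s$-th strip, it is the monodromy along a small counterclockwise circle around $x_s+ih$. The cycles of $\sigma_h$ correspond to the points of $X$ over $x_1+ih,\dots,x_t+ih$, and the size of a cycle is the local degree of $f$. So $\sum_h|\sigma_h|=N$. Put $y_P=\im c_P$, and let $C_j$ be the cycle corresponding to $p_j$. By Lemma \ref{functions}, these data form a column. We obtain a map
\[
\Psi:\widetilde\Phi\longrightarrow\cC .
\]
It is continuous, because critical values and marked points vary continuously, and the monodromy along a fixed loop avoiding the critical values is locally constant.

We claim that $\Psi$ is a covering map onto a union of components of $\cC$. Let $\gamma\in\cC$, and let $\epsilon$ be small. Consider the disjoint rectangles
\[
Q=\{|\re-x_s|<\eta,\ |\im-h|<\epsilon\},
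\]
where $h$ runs over the special heights of $\gamma$. A function $f$ lying over $\gamma'\in U_\epsilon(\gamma)$ has all its finite critical values in these rectangles. Its monodromy along $\partial Q$ is $\sigma_h$, restricted to the sheets over the $s$-th strip. The factorization of $\sigma_h$ given by $\gamma'$ is reduced. So the Riemann--Hurwitz formula shows that $f^{-1}(Q)$ is a union of discs, one for each cycle of this restriction.

Let $\gamma''$ be any other column in $U_\epsilon(\gamma)$. Remove these discs, and glue in the branched covers of the rectangles described by $\gamma''$, with their marked points. The new pieces are again discs, and each has the same total ramification as the one it replaces. The rest of the surface is unchanged. Hence connectedness, the genus, the poles, the level structure and the real parts are all preserved. This operation is reversible, and gives a bijection
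\[
\Psi^{-1}(U_\epsilon(\gamma))\cong\Psi^{-1}(\gamma)\times U_\epsilon(\gamma).
\]
It is a homeomorphism, by the usual local description of Hurwitz spaces. To recall that description, the universal deformation of $f$ with fixed pole orders is obtained by replacing the local model $u^k$ at each critical point with $u^k+c_{k-2}u^{k-2}+\dots+c_0$. By the Riemann existence theorem, these polynomials realize every reduced factorization of a $k$-cycle, at any given critical values. Their coefficients tend to zero exactly when their critical values do. This proves the claim.

The filtration of Proposition \ref{cells} therefore lifts to $\widetilde\Phi$. Its successive differences are again disjoint unions of open cells of dimension $\delta$. A local system on such a cell has compactly supported cohomology only in degree $\delta$. Lemma \ref{basic}(1) and (3) give $c(\Phi)\geq c(\widetilde\Phi)\geq\delta$.
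\end{proof}

\subsection{Letting the pole orders drop}

For a marked point $x$, let $\mu^x$ be obtained from $\mu$ by adding $1$ to the entry at $x$.

\begin{proposition}\label{vanishF}
We have $c(\cF_I(\mu))\geq d^*(\mu)$ for all $\mu$ and $I$ as above. In particular, $c(\cF(\mu))\geq d^*(\mu)$.
\end{proposition}

\begin{proof}
We use descending induction on $|I|$. The case $I=\bz$ is Proposition \ref{hurwitz}. Otherwise choose $z_i\notin I$. We keep the other entries of $\mu$ fixed and use descending induction on $a_i$.

Suppose first that $a_i$ is large. Then an element of $\cE$ is determined by its jet at $z_i$. So $\varphi^\vee$ is already surjective on the principal parts at $z_i$. Hence $\cF(\mu)$ is a vector bundle of rank $-e(\mu)$, and the principal parts at the other points can be prescribed freely. Every fiber of $\cF_I(\mu)\to\cM$ is therefore isomorphic to $(\CC^*)^{|I|}\times\CC^{-e(\mu)-|I|}$. Lemma \ref{basic}(2) gives
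\[
c(\cF_I(\mu))\geq-2e(\mu)-|I|.
\]
This is at least $d^*(\mu)=\dim\cM-e(\mu)$ once $a_i$ is large enough.

For the inductive step, put $\mu'=\mu^{z_i}$, so that $d^*(\mu')=d^*(\mu)+1$. The space $\cF_I(\mu)$ is closed in $\cF_I(\mu')$, with complement $\cF_{I\cup\{z_i\}}(\mu')$. The latter two spaces have $c\geq d^*(\mu)+1$, by the two induction hypotheses. Lemma \ref{basic}(1) gives $c(\cF_I(\mu))\geq d^*(\mu)$.
\end{proof}

\section{The Lefschetz theorem}\label{sec:lef}

In this section, we return to differentials and prove the first three theorems.

\begin{proof}[Proof of Theorem \ref{main2}]
We show by induction on $|I|$ that
\begin{equation}\label{vanishV}
c(\cV_I(\mu))\geq d(\mu)+1
\end{equation}
for all $\mu$, $R$ and $I\subset\bz\sqcup\bp$. For $I=\emptyset$, this follows from Propositions \ref{fourier} and \ref{vanishF}.

Let $x\notin I$. If $x=p_j$, $b_j=1$ and $\{p_j\}\in R$, then $\cV_{I\cup\{x\}}(\mu)$ is empty and there is nothing to prove. In all other cases,
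\[
\cV_{I\cup\{x\}}(\mu)=\cV_I(\mu)\setminus\cV_I(\mu^x),\qquad d(\mu^x)=d(\mu)-1 .
\]
Here, if $x$ is a simple pole for $\mu$, we regard it as a zero of order $0$ for $\mu^x$ and remove it from its part of $R$. This changes neither $m+n$ nor $|R|$. Lemma \ref{basic}(1) now gives \eqref{vanishV} for $I\cup\{x\}$.

If $I\neq\emptyset$, then $\cV_I(\mu)$ misses the zero section, so it is a principal $\CC^*$-bundle over $\cZ_I(\mu)$. Lemma \ref{basic}(4) gives $c(\cZ_I(\mu))\geq d(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For any tuple $\kappa$ and any $x\in\bz$, the space $\cZ(\kappa^x)$ is closed in $\cZ(\kappa)$, with complement $\cZ_{\{x\}}(\kappa)$. By Theorem \ref{main2}, the complement has no compactly supported cohomology in degrees at most $d(\kappa)-1=d(\kappa^x)$. By \eqref{les}, the restriction
\[
H^k_c(\cZ(\kappa);\LL)\longrightarrow H^k_c(\cZ(\kappa^x);\LL)
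\]
is bijective for $k<d(\kappa^x)$ and injective for $k=d(\kappa^x)$. Start from $\kappa=(0,\dots,0,-b_1,\dots,-b_n)$, for which $\cZ(\kappa)=\PP\cE$, and raise the entries one at a time until $\mu$ is reached. Since $d$ decreases at each step, the composite map has the stated properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Here $\cZ(\mu)=\PP\cH_g(\mu)$ and $d\coloneqq d(\mu)=2g-2+m$. The pullback from $\cM_{g,m}$ to $\PP\cE$ is injective on $H^*_c$, by the projective bundle formula. So Theorem \ref{main1} shows that
\[
H^k_c(\cM_{g,m};\LL^\vee)\longrightarrow H^k_c(\PP\cH_g(\mu);\LL^\vee)
\]
is injective for $k\leq d$. We have $2\dim\cM_{g,m}-d=4g-4+m$, so for $k=d$ the Poincar\'e dual of this map is the Gysin map in the statement. This proves surjectivity.

Theorem \ref{main2} with $I=\bz$ gives $H_c^{k-1}(\PP\cH_g(\mu);\LL^\vee)=0$ for $k\leq d$. Together with the injectivity above and \eqref{les}, this shows that $H^k_c(\cM_{g,m}\setminus\PP\cH_g(\mu);\LL^\vee)=0$ for $k\leq d$. Poincar\'e duality gives the second assertion.
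\end{proof}

\section{Top-weight cohomology}\label{sec:top}

In this section, we take $\LL=\QQ$ and pass to weight zero.

\begin{proof}[Proof of Theorem \ref{main4}]
The restriction map in Theorem \ref{main1} is a morphism of mixed Hodge structures, and $W^k(\PP\cE)=W^k(\cM)$. This proves the first assertion. If $r(\mu)=0$, then $\PP\cH_g^R(\mu)=\cZ_{\bz}(\mu)$. Its group $W^k$ vanishes for $k<d(\mu)$ by Theorem \ref{main2}, and for $k>d(\mu)$ by Section \ref{subsec:weight}. The same then holds for each connected component.
\end{proof}

We will use the following consequence. Suppose that $Y$ has a finite filtration by closed subvarieties $Y_k$. Suppose also that $Y_k\setminus Y_{k-1}$ is a disjoint union of finite quotients of projectivized generalized strata, all of dimension $k$. The spectral sequence of the filtration is
\[
E_1^{k,l}=W^{k+l}(Y_k\setminus Y_{k-1})\ \Longrightarrow\ W^{k+l}(Y).
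\]
By Theorem \ref{main4}, it is concentrated in the row $l=0$. Therefore
\begin{equation}\label{complex}
W^k(Y)\cong H^k\bigl(\dots\to W^k(Y_k\setminus Y_{k-1})\to W^{k+1}(Y_{k+1}\setminus Y_k)\to\cdots\bigr),
\end{equation}
where the arrows are the connecting homomorphisms of \eqref{les}.

\subsection{The graph complex}

\begin{proof}[Proof of Theorem \ref{main5}]
Let $Y$ be the projectivized Hodge bundle over $\cM_g$. Let $Y_{2g-2+\ell}$ be the closed subset of differentials with at most $\ell$ distinct zeroes. The corresponding difference is the disjoint union of the spaces $\PP\cH_g(\lambda)/\Aut\lambda$ with $\ell(\lambda)=\ell$. So the complex in \eqref{complex} is $C^\bullet$, shifted by $2g-2$. By \eqref{cgp},
\[
H^\ell(C^\bullet)\cong W^{2g-2+\ell}(Y)\cong W^{2g-2+\ell}(\cM_g)\cong H^{\ell-2}(\GC)_g .
\]

For the second assertion, take $m=1$, $n=0$ and $\mu=(2g-3-k)$. Then $r(\mu)=k+1$ and $d(\mu)=2g+k$. The map $\pi:\cM_{g,1}\to\cM_g$ is proper. Its pullback is injective on $H^*_c$, since $\pi_*(\psi\cup\pi^*\xi)=(2g-2)\xi$, where $\psi$ is the class of the relative cotangent bundle. Theorem \ref{main4} now gives injections
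\[
H^k(\GC)_g\cong W^{2g+k}(\cM_g)\hookrightarrow W^{2g+k}(\cM_{g,1})\hookrightarrow W^{2g+k}(\cZ(\mu)).
\]
The space $\cZ(\mu)$ contains $\PP\cH_g(2g-3-k,1^{k+1})/S_{k+1}$ as an open subset. The complement consists of strata with fewer zeroes, so it has dimension less than $2g+k$. By \eqref{les}, the last group is a quotient of $W(2g-3-k,1^{k+1})^{S_{k+1}}$.
\end{proof}

\subsection{Breaking up a zero}

\begin{proof}[Proof of Theorem \ref{main6}]
For (1), let $Y=\cZ_{\bz\sqcup\bp}(\mu)$. A point of $Y$ has exactly $r$ unmarked zeroes, counted with multiplicity. Filter $Y$ by the number $\ell$ of distinct unmarked zeroes. The strata are the spaces $\PP\cH^R_g(\lambda,\mu)/\Aut\lambda$, of dimension $d(\mu)-r+\ell(\lambda)$. By \eqref{complex},
\[
H^\ell(C^\bullet(\mu))\cong W^{d(\mu)-r+\ell}(Y).
\]
This vanishes for $\ell<r$, by Theorem \ref{main2}.

For (2), let $\kappa$ be obtained from $\mu$ by lowering $a_1$ by one. Then $r(\kappa)=1$ and $d(\kappa)=d(\mu)+1$. Let $I$ consist of all marked points except $z_1$. It is nonempty, since $m+n\geq2$. The space $\cZ_I(\kappa)$ is the disjoint union of the closed stratum $\PP\cH^R_g(\mu)$ and the open stratum $\PP\cH^R_g(1,\kappa)$. So \eqref{les} gives an exact sequence
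\[
W^{d(\mu)}(\cZ_I(\kappa))\longrightarrow W(\mu)\longrightarrow W(1,\kappa).
\]
The first group vanishes by Theorem \ref{main2}.
\end{proof}

\end{document}
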